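# Torsion in $K_1$ of an elliptic curve over a $p$-adic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over a finite extension of $\mathbb Q_p$. We prove that the torsion subgroup of $K_1(E)$ is finite, and that the regulator $K_2(E)\otimes\mathbb Z_\ell\to H^2_{\rm et}(E,\mathbb Z_\ell(2))$ is surjective for every prime $\ell$, including $\ell=p$. No condition is imposed on the field or on the reduction. We also determine $K_1(E)$ up to a uniquely divisible summand.

## 1. Introduction

This paper concerns the torsion in $K_1$ of a curve over a $p$-adic field, and the related question of whether $K_2$ of the curve generates its étale cohomology. We settle both for curves of genus one. The results are stated in Section 1.4; the main new point is the $p$-primary part of Theorem 1.1.

Throughout, $K$ is an extension of $\mathbb Q_p$ of finite degree $d$, and a curve is smooth, projective and geometrically connected.

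### 1.1. Background

For a curve $C$ over $K$, the tame symbols at the closed points define
$$SK_1(C)=\operatorname{Coker}\Big[K_2(K(C))\to\bigoplus_x K(x)^\times\Big],$$
and $K_1(C)\cong K^\times\oplus SK_1(C)$. Let $V(C)$ be the kernel of the norm $SK_1(C)\to K^\times$. By the class field theory of Bloch [Bl] and Saito [Sa], $V(C)$ is the direct sum of a finite group and a divisible group.

Class field theory does not see the divisible summand. The problem, recorded in [AS, Appendix], is whether this summand is uniquely divisible, or equivalently whether $K_1(C)_{\rm tors}$ is finite. Its prototype is Merkurjev's theorem that $K_2(K)_{\rm tors}$ is finite [Me].

### 1.2. Known results

For $\ell\ne p$, the $\ell$-primary torsion is finite when $C$ has good reduction (Colliot-Thélène and Raskind [CR]) and when $C$ is a Tate curve (T. Sato; see [As, §1]). Gupta, Krishna and Rathore [GKR] have recently proved prime-to-$p$ finiteness theorems in higher dimension. Hiranouchi and Sugiyama [HS] treat higher Chow groups of larger weight.

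For $\ell=p$ much less is known. Asakura [As] proved finiteness, together with surjectivity of the $p$-adic regulator, for Tate curves over subfields of cyclotomic extensions of $\mathbb Q_p$. To our knowledge this has remained the best general result in genus one. On the other hand, Asakura and Saito [AS, Appendix] showed that the torsion is infinite for generic curves of genus at least two.

### 1.3. Method

We take our plan from Kondo and Yasuda [KY], who solved the analogous problem over global function fields. They observe that the divisible part of $H^3_{\mathcal M}(-,\mathbb Z(2))$ is uniquely divisible exactly when a certain boundary map from $K_2$ has finite cokernel [KY, §2.2]. They then supply enough elements of $K_2$, and read off the finite quotient from étale cohomology.

Their supply of elements is global, and we need a different one. We show that the divisible part of $V(E)$ consists of $p$-adic limits of tame symbols, and that its torsion is represented on torsion points of $E$. We then turn such a limit into an actual tame symbol by moving the zeros and poles of the functions involved.

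In genus one this gives as many unknowns as equations. The work lies in enlarging the system until its Jacobian determinant is nonzero at an approximate solution. The idea of deforming a rigid configuration is familiar from rational curves on K3 surfaces [BHT], and degenerations are used to produce higher Chow cycles in [CL].

### 1.4. Statement of results

**Theorem 1.1.** *Let $C$ be a curve over $K$ whose Jacobian is isogenous over $\overline K$ to a product of elliptic curves, for example any curve of genus one.*

1. *The group $V(C)$ is the direct sum of a finite group and a uniquely divisible group. In particular, $K_1(C)_{\rm tors}$ is finite.*
2. *For every prime $\ell$, the regulator $K_2(C)\otimes\mathbb Z_\ell\to H^2_{\rm et}(C,\mathbb Z_\ell(2))$ is surjective.*

**Theorem 1.2.** *Let $E$ be an elliptic curve over $K$. Then $K_1(E)$ is the direct sum of $K^\times\oplus K^\times$, a uniquely divisible group, and the finite group*
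$$\bigoplus_\ell\big((T_\ell E)_{\operatorname{Gal}(\overline K/K)}\big)_{\rm tors}.$$

### 1.5. Higher genus

On a curve of genus $g$, deforming a function imposes $g$ conditions on its divisor and frees one scaling constant. For $g\geq2$ our system is therefore overdetermined. By [AS], Theorem 1.1 does fail for generic curves of every genus $g\geq 2$.

### 1.6. Organization

Section 2 defines limits of boundaries and states two propositions about them. Section 3 computes the derivative of the tame symbol in a family. Section 4 constructs the auxiliary functions. Section 5 proves the two propositions and the theorems.

## 2. Torsion and limits of boundaries

In this section we give generators for $V(E)$ and for its $\ell$-torsion, and we formulate the two statements on which the theorems rest.

### 2.1. Notation

For an abelian group $M$, let $M_{\rm div}$ be its maximal divisible subgroup, $M^{\rm red}=M/M_{\rm div}$, $M[n]$ its $n$-torsion, and $M\{\ell\}$ its $\ell$-primary torsion.

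For a curve $C$, the kernel and cokernel of the tame symbol map are $H^2_{\mathcal M}(C,\mathbb Z(2))$ and $H^3_{\mathcal M}(C,\mathbb Z(2))$. By localization, $K_2(C)$ surjects onto the former. The regulator is the composite of this surjection with the étale cycle map.

The Merkurjev–Suslin theorem gives an exact sequence [Su, 23.4]
$$0\to H^2_{\mathcal M}(C,\mathbb Z(2))/n\to H^2_{\rm et}(C,\mathbb Z/n(2))\xrightarrow{\ \beta\ }SK_1(C)[n]\to0. \tag{2.1}$$
The middle term is identified with $H^2_{\mathcal M}(C,\mathbb Z/n(2))$, compatibly with products [GL], and $\beta$ is the Bockstein map. Since $K$ is $p$-adic, the middle term is finite. Hence $SK_1(C)[n]$ is finite.

Let $E$ be an elliptic curve over $K$ with origin $O$ and first Weierstrass coordinate $X$. Put $Z(E)=\bigoplus_{x\ne O}K(x)^\times$, and define $\partial:K_2(K(E))\to Z(E)$ by
$$\partial_x\{f,g\}=(-1)^{ab}(g^a/f^b)(x),\qquad a=\operatorname{ord}_xf,\quad b=\operatorname{ord}_xg.$$
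We call the elements of $\operatorname{Im}\partial$ *boundaries*. The point $O$ splits the norm, so we may identify $V(E)$ with $Z(E)/\operatorname{Im}\partial$.

For $P\in E(K)$ and $a\in K^\times$, let $[P,a]\in V(E)$ be the class of $a$ placed at $P$, with $[O,a]=0$. The relations $\partial\{f,a\}$ show that $[P,a]$ is bilinear. For a finite extension $L/K$, the norm maps commute with $\partial$ and induce $N_{L/K}:V(E_L)\to V(E)$.

### 2.2. Generators

**Lemma 2.1.** *Suppose that $\mu_\ell\subset K$ and $E[\ell]\subset E(K)$. Then $V(E)[\ell]$ is generated by the classes $[Q,a]$ with $Q\in E[\ell]$ and $a\in K^\times$.*

*Proof.* By the Hochschild–Serre spectral sequence, the graded pieces of $H^2_{\rm et}(E,\mathbb Z/\ell(2))$ are subquotients of
$$H^2(K,\mu_\ell^{\otimes2}),\qquad E[\ell]\otimes K^\times/\ell,\qquad \mu_\ell.$$
The first group is generated by Hilbert symbols, and $H^1_{\rm et}(E,\mu_\ell)\to E[\ell]$ is onto. Hence $H^2_{\rm et}(E,\mathbb Z/\ell(2))$ is generated by the products $\alpha\cup a$ and $\zeta\cup c_1(O)$, where $\alpha\in H^1_{\rm et}(E,\mu_\ell)$, $a\in K^\times$ and $\zeta\in\mu_\ell$.

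The classes $a$ and $c_1(O)$ are integral. Thus $\beta(\alpha\cup a)$ is, up to sign, the product of $a$ with the image $(Q)-(O)$ of $\alpha$ in $\operatorname{Pic}(E)[\ell]$. Likewise $\beta(\zeta\cup c_1(O))$ is supported at $O$. The claim follows from (2.1). ∎

The next lemma is the degree reduction of Bass and Tate [BT], carried out on $E$.

**Lemma 2.2.** *The group $V(E)$ is generated by the classes $N_{L/K}[P,a]$ with $[L:K]\le2$, $P\in E(L)$ and $a\in L^\times$.*

*Proof.* Let $x$ be a closed point of degree $m\ge3$, and let $a\in K(x)^\times$. Put $k=\lfloor m/2\rfloor+1$, so that $k<m<2k$. The space $H^0(E,\mathcal O(kO))$ has dimension $k$, and none of its nonzero elements vanishes at $x$. It therefore contains nonzero elements $g_1,g_2$ with $g_1(x)=a\,g_2(x)$.

Choose $f$ with divisor $(x)+(P)-(m+1)(O)$, where $P\in E(K)$. Then $\partial\{f,g_1/g_2\}$ has component $a$ at $x$, and its other components lie at points of degree less than $m$. We conclude by induction on $m$. ∎

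### 2.3. Limits of boundaries

**Definition 2.3.** An element of $Z(E)$ is a *limit of boundaries* if it lies in the closure of $\partial\Xi$ for some finitely generated subgroup $\Xi\subset K_2(K(E))$. The closure is taken in a finite product of the groups $K(x)^\times$ containing $\partial\Xi$.

These elements form a subgroup containing the boundaries. We write $D(E)$ for its image in $V(E)$. Since norms are continuous, $N_{L/K}D(E_L)\subset D(E)$.

**Lemma 2.4.** *The group $D(E)$ is divisible.*

*Proof.* Let $M$ be the closure of $\partial\Xi$. It is a closed subgroup of a group of the form $\mathbb Z^a\times\mathbb Z_p^b\times(\text{finite})$, so $nM$ is open in $M$ for every $n\geq1$. Hence $M=\partial\Xi+nM$. ∎

The following two propositions are proved in Section 5.

**Proposition 2.5.** *There is an integer $N\ge1$ such that $N\cdot V(E)\subset D(E)$.*

**Proposition 2.6.** *A limit of boundaries that is supported on $K$-rational torsion points is a boundary.*

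## 3. Deformations of symbols

We now let the functions in a symbol vary, and compute the first-order variation of its tame symbols. We write $|f|\subset E(\overline K)$ for the set of zeros and poles of a function $f$.

### 3.1. Configurations

A *configuration* is a tuple $(f_1,\dots,f_r)$ in $K(E)^\times$ that is multiplicatively independent modulo $K^\times$. Put
$$Y=\bigcup_i|f_i|\setminus\{O\},\qquad Y^+=Y\cup\{O\}.$$
The vectors $\mathbf n_i=(\operatorname{ord}_yf_i)_{y\in Y}$ are linearly independent.

Let $G$ be the group of Galois-equivariant maps $Y\to\overline K^\times$. It is the part of $Z(E)$ supported on $Y$, and it is the group of $K$-points of a torus of dimension $|Y|$. Let $\mathfrak g$ be its Lie algebra. Let $G^1\subset G$ be the subgroup of elements congruent to $1$ modulo $p^2$. The logarithm maps $G^1$ isomorphically onto a $\mathbb Z_p$-lattice in $\mathfrak g$.

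Let $B$ be the $K$-variety whose geometric points are the pairs $b=(t,\kappa)\in E(\overline K)^Y\times(\overline K^\times)^r$ such that

- $\sum_{y\in Y}\operatorname{ord}_y(f_i)\,t_y=O$ for every $i$;
- the points $y+t_y$ are pairwise distinct and different from $O$.

It is open in an algebraic group of dimension $(|Y|-r)+r$. Hence $B$ is smooth of dimension $|Y|$. Let $o\in B(K)$ be the identity element.

For $b\in B$, let $f_{i,b}$ be the function whose divisor is obtained from that of $f_i$ by replacing each $y\in Y$ by $y+t_y$, normalized by $(f_{i,b}/f_i)(O)=\kappa_i$. By the seesaw principle it depends algebraically on $b$. It lies in $K(E)$ when $b\in B(K)$.

Let $\Lambda$ be the free abelian group on a finite set of pairs of the form $(f_i,f_j)$ or $(f_i,a)$ with $a\in K^\times$. Sending these pairs to $\{f_{i,b},f_{j,b}\}$ and $\{f_{i,b},a\}$ defines a symbol $\lambda_b$ for each $\lambda\in\Lambda$. We put
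$$u_b(\lambda)=\big(\partial_{y+t_y}\lambda_b\big)_{y\in Y}.$$
For $b\in B(K)$ this is an element of $G$, and $\partial\lambda_b$ has no other components.

The map $b\mapsto u_b(\lambda)$ is a morphism from $B$ to the torus. Its logarithmic derivative at $o$ is a linear map
$$J(\lambda):T_oB\to\mathfrak g$$
between $K$-vector spaces of the same dimension, and it is additive in $\lambda$. After fixing bases, $\Delta(\lambda)=\det J(\lambda)$ is a homogeneous polynomial of degree $|Y|$ on $\Lambda\otimes K$.

### 3.2. The derivative

Here we work over $\overline K$. Fix an invariant differential $\omega\neq0$ on $E$, and let $\delta$ be the dual derivation. Put
$$\Theta=\Big\{t\in\overline K^{Y^+}:\ \sum_y\operatorname{ord}_y(f_i)\,t_y=0\text{ for all }i\Big\}.$$
This space contains the vector $\mathbf 1=(1,\dots,1)$. If $\Theta_0$ is the subspace defined by $t_O=0$, then $\Theta=\Theta_0\oplus\overline K\mathbf 1$ and $T_oB\otimes\overline K=\Theta_0\oplus\overline K^r$.

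Let $f$ be a monomial in the $f_i$, and let $t\in\Theta$. There is a function $\phi_{f,t}$, unique up to an additive constant, such that $\phi_{f,t}\,\omega$ has at most simple poles, with residue $-\operatorname{ord}_y(f)t_y$ at each $y\in|f|$ and no other poles. It is the first-order variation of $\log f$ when the points move by $t$. For $y\in Y^+\setminus|f|$, the variation of $\log f(y)$ is therefore
$$\psi_{f,t}(y)=\phi_{f,t}(y)+t_y\frac{\delta f}{f}(y).$$

When $|f|\cap|g|=\emptyset$, we define a bilinear form on $\Theta$ by
$$S_{f,g}(t,t')=\sum_{y\in|f|}\operatorname{ord}_y(f)\,t'_y\,\psi_{g,t}(y)-\sum_{y\in|g|}\operatorname{ord}_y(g)\,t'_y\,\psi_{f,t}(y).$$
It does not depend on the additive constants, because $t'\in\Theta$.

**Lemma 3.1.**

1. *The form $S_{f,g}$ is symmetric, and $\mathbf 1$ lies in its radical.*
2. *If $t$ and $t'$ take constant values $\tau$ and $\tau'$ on $|g|$, then*
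$$S_{f,g}(t,t')=\sum_{y\in|f|}\operatorname{ord}_y(f)\frac{\delta g}{g}(y)\,(t_y-\tau)(t'_y-\tau').$$
3. *Let $\lambda=\sum_{i<j}\lambda_{ij}(f_i,f_j)$ involve only pairs with $|f_i|\cap|f_j|=\emptyset$. Suppose that the alternating matrix $(\lambda_{ij})$ is invertible, and that $S_\lambda=\sum_{i<j}\lambda_{ij}S_{f_i,f_j}$ has radical $\overline K\mathbf 1$. Then $\Delta(\lambda)\ne0$.*

*Proof.* The residue theorem for $\phi_{f,t'}\phi_{g,t}\,\omega$ gives
$$\sum_{y\in|f|}\operatorname{ord}_y(f)t'_y\phi_{g,t}(y)=-\sum_{y\in|g|}\operatorname{ord}_y(g)t_y\phi_{f,t'}(y).$$
Substituting this into the definition shows that $S_{f,g}$ is symmetric. For $t=\mathbf 1$ we may take $\phi_{f,t}=-\delta f/f$, so that $\psi_{f,t}=0$, and likewise for $g$. This proves (1).

For (2), claim (1) lets us assume that $\tau=\tau'=0$. Then $\phi_{g,t}$ is constant and the second sum vanishes.

For (3), note that $J(\lambda)$ sends $\dot\kappa\in\overline K^r$ to $\sum_{i,j}\lambda_{ij}\dot\kappa_j\mathbf n_i$. It thus maps $\overline K^r$ isomorphically onto the span of the $\mathbf n_i$. The quotient of $\overline K^Y$ by this span is the dual of $\Theta_0$. The induced map $\Theta_0\to\Theta_0^\vee$ is $S_\lambda$, which is invertible by assumption. ∎

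## 4. Enlarging a configuration

The goal of this section is the following proposition. Its third assertion will allow us to make the derivative invertible without changing the limit of the tame symbols.

**Proposition 4.1.** *Let $(f_1,\dots,f_r)$ be a configuration such that $r$ is odd and $O\in|f_i|$ for some $i$. After multiplying the $f_i$ by constants, we can enlarge it to a configuration $(f_1,\dots,f_r,h_1,\dots,h_m)$ with the following properties. Let $\Lambda'$ be the free abelian group on the pairs $(f_i,h_k)$ and $(h_k,h_l)$, $k<l$.*

1. *All components of the elements of $u_o(\Lambda')$ are units.*
2. *The $\mathbb Q_p$-linear map $\operatorname{Log}:\Lambda'\otimes\mathbb Q_p\to\mathfrak g$ extending $\lambda\mapsto\log u_o(\lambda)$ is surjective.*
3. *The kernel of $\operatorname{Log}$ contains an element $\mu$ with $\Delta(\mu)\ne0$.*

### 4.1. The auxiliary functions

Write $Y_0^+=\{y_1,\dots,y_n\}$ for the set $Y^+$ of the given configuration, and note that $r<n$. We reserve $Y$ for the enlarged configuration. Fix a prime number
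$$m>\max\big(6d+2,\ (d+1)n\big).$$
Choose distinct points $R,R'\in E(K)\setminus Y_0^+$, and scale the $f_i$ so that $f_i(R)=1$.

For $c=(R_k,s_k)_{1\le k\le m}\in(E^2)^m$, put
$$P_{k,1}=R_k+s_k,\qquad P_{k,2}=R_k-s_k,\qquad P_{k,3}=R_k.$$
Let $H\subset(E^2)^m$ be the open subvariety where these $3m$ points are distinct and lie outside $Y_0^+\cup\{R'\}$. For $c\in H$ we define
$$h_k(y)=\frac{X(y-R_k)-X(s_k)}{X(R'-R_k)-X(s_k)}.$$
Its divisor is $\sum_a\epsilon_a(P_{k,a})$, where $(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-2)$, and $h_k(R')=1$.

The spaces $T_oB$ and $\mathfrak g$ depend only on the labels and multiplicities of the points, and not on $c$. We write $\Delta_c$ for the determinant attached to $c$. Its coefficients are regular functions on $H$.

Let $U\subset H(K)$ be the open set where assertion (1) holds. It is not empty. Indeed, take the $R_k$ distinct and close to $R$, and then take the $s_k$ close to $O$. All the values $f_i(P_{k,a})$, $h_k(y_i)$ and $h_k(P_{l,a})$, $l\ne k$, are then close to $1$.

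### 4.2. Nonvanishing of the determinant

Let $\Lambda_*\subset\Lambda'$ be spanned by the pairs $(h_k,h_{k+1})$ with $k<m$ and the pairs $(f_i,h_k)$ with $k\le n$.

**Lemma 4.2.** *There is $\lambda_*\in\Lambda_*$ such that $c\mapsto\Delta_c(\lambda_*)$ is not identically zero.*

*Proof.* The two conditions of Lemma 3.1(3) are open on the irreducible variety $H_{\overline K}\times(\Lambda_*\otimes\overline K)$, and $\Lambda_*$ is Zariski dense in the second factor. So it is enough to satisfy the conditions separately.

Since $m-r$ is even, the first condition holds for
$$(f_1,h_1)+\dots+(f_r,h_r)+(h_{r+1},h_{r+2})+\dots+(h_{m-1},h_m).$$

For the second, we take $c$ general and use the following fact. If $S$ and $S'$ are symmetric forms and $W$ is the radical of $S$, then for all but finitely many $\varepsilon$,
$$\operatorname{rank}(S+\varepsilon S')\ge\operatorname{rank}S+\operatorname{rank}(S'|_W). \tag{4.1}$$
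To see this, add to a complement of $W$ a maximal subspace of $W$ on which $S'$ is nondegenerate. The lowest term in $\varepsilon$ of the determinant on this sum is nonzero.

Let $W_k\subset\Theta$ consist of the vectors that are constant on $|h_1|\cup\dots\cup|h_k|$.

*Step 1: the radical of $S_{h_1,h_2}$ is $W_2$.* Write $P_a=P_{1,a}$ and $Q_b=P_{2,b}$. The form factors through the three-dimensional space $\Theta/W_2$, and it depends rationally on the points.

Let $\eta$ be a parameter at $O$ with $\delta\eta(O)=1$. Along the divisor $P_a=Q_b$, the polar part of $\psi_{h_2,t}(P_a)$ is $\epsilon_b(t_{P_a}-t_{Q_b})/\eta(P_a-Q_b)$. The same holds with the two functions exchanged. Hence the polar part of the quadratic form $S_{h_1,h_2}$ is
$$\epsilon_a\epsilon_b\,\frac{(t_{P_a}-t_{Q_b})^2}{\eta(P_a-Q_b)}.$$

Let $\theta$ be a point of order three and $R_0$ a general point. Consider the parameter value
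$$(P_1,P_2,P_3)=(R_0+\theta,\ R_0-\theta,\ R_0),\qquad (Q_1,Q_2,Q_3)=(R_0+\theta,\ R_0,\ R_0-\theta).$$
Exactly three coincidences occur there, namely $P_1=Q_1$, $P_2=Q_3$ and $P_3=Q_2$.

Suppose that the three corresponding linear forms $t_{P_a}-t_{Q_b}$ vanish at $t$. Then $t_{P_1}+t_{P_2}=2t_{P_3}$ and $t_{P_1}+t_{P_3}=2t_{P_2}$, so $t\in W_2$. These forms are therefore coordinates on $\Theta/W_2$.

Near this parameter value, the matrix of $S_{h_1,h_2}$ in these coordinates is a regular matrix plus a diagonal matrix with entries $\epsilon_a\epsilon_b/\eta(P_a-Q_b)$. Multiplying its determinant by the three functions $\eta(P_a-Q_b)$ gives a unit. Hence the determinant is not identically zero.

*Step 2: some combination of the forms $S_{h_k,h_{k+1}}$ has radical $W_m$.* Suppose that a combination of those with index less than $k$ has radical $W_k$. Put $\rho=\delta h_k/h_k$. By Lemma 3.1(2), the restriction of $S_{h_{k+1},h_k}$ to $W_k$ is the pull-back of
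$$\sum_a\epsilon_a\,\rho(P_{k+1,a})\,z_a^2\qquad\text{on the plane }z_1+z_2=2z_3,$$
and this plane is $W_k/W_{k+1}$.

For general points the values of $\rho$ are nonzero, and the form is degenerate only if
$$\frac1{\rho(R_{k+1}+s_{k+1})}+\frac1{\rho(R_{k+1}-s_{k+1})}=\frac2{\rho(R_{k+1})}.$$
This is not an identity, as one sees by letting $R_{k+1}+s_{k+1}$ approach a zero of the nonconstant function $\rho$. By (4.1) we obtain a combination with radical $W_{k+1}$.

*Step 3: the original points.* Choose a monomial $g$ in the $f_i$ with $\operatorname{ord}_yg\ne0$ for all $y\in Y_0^+$. For $t\in W_m$, let $\tau$ be its value at the new points. The map $t\mapsto(t_y-\tau)_{y\in Y_0^+}$ embeds $W_m/\overline K\mathbf 1$ in $\overline K^n$.

By Lemma 3.1(2), the restriction of $\sum_{k\le n}\alpha_kS_{g,h_k}$ to $W_m$ is the pull-back of the diagonal form with entries
$$\operatorname{ord}_y(g)\sum_{k\le n}\alpha_k\frac{\delta h_k}{h_k}(y),\qquad y\in Y_0^+.$$
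As functions of $(R_k,s_k)$, the $n$ values $(\delta h_k/h_k)(y)$ are linearly independent, because their polar divisors have no common component. For general $c$ we can therefore prescribe the entries arbitrarily.

Every subspace of $\overline K^n$ is nondegenerate for some diagonal form: choose coordinates onto which it projects isomorphically, and take the sum of their squares. A last application of (4.1) gives a form with radical $\overline K\mathbf 1$. This proves the lemma. ∎

### 4.3. Collisions

For $\lambda\in\Lambda'$, we regard the components of $u_o(\lambda)$ as functions of $c$. This gives a vector $u(\lambda)=(u_y(\lambda))_{y\in Y}$ of invertible functions on $H_{\overline K}$.

**Lemma 4.3.** *There are homomorphisms $v_1,\dots,v_d:\overline K(H)^\times/\overline K^\times\to\mathbb Z$ and disjoint sets $I_1,\dots,I_d$ of basis elements of $\Lambda'$ such that, for each $j$:*

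1. *the vectors $v_j(u(\lambda))$, $\lambda\in I_j$, form a basis of $\mathbb Q^Y$;*
2. *$v_j(u(\lambda))=0$ if $\lambda\in\Lambda_*$, or if $\lambda\in I_{j'}$ with $j'\ne j$.*

*Proof.* An *edge* will mean a pair $\gamma=\{y,y'\}$, where $y'\in|h_k|$ and where $y$ lies in $Y_0^+$ or in some $|h_l|$ with $l\ne k$. The equation $y=y'$ defines a prime divisor of $(E^2)^m_{\overline K}$. At its generic point there is no other coincidence among our points and $R'$. Let $v_\gamma$ be its valuation.

Let $\mathbf e_y$ be the standard basis of $\mathbb Q^Y$, and put $\mathbf e_O=0$. For a basis element $(f,g)$ of $\Lambda'$, the formula for the tame symbol gives
$$v_\gamma(u(f,g))=\big(\operatorname{ord}_yf\cdot\operatorname{ord}_{y'}g-\operatorname{ord}_{y'}f\cdot\operatorname{ord}_yg\big)(\mathbf e_y-\mathbf e_{y'}). \tag{4.2}$$
Thus an edge between $|h_k|$ and $|h_l|$ affects only the pair formed by $h_k$ and $h_l$. An edge between $Y_0^+$ and $|h_k|$ affects only pairs $(f_i,h_k)$, and it affects at least one of them.

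Read the index $k$ modulo $m$. For $1\le j\le d$, consider the graph on $Y^+$ with edges
$$\{P_{k,a},\,P_{k+3j+a-2,\,1}\}\quad(k\in\mathbb Z/m,\ 1\le a\le3),\qquad \{y_i,\,P_{jn+i,\,1}\}\quad(1\le i\le n).$$
Since $m$ is prime, the edges with $a=1$ connect all the points $P_{k,1}$. Every other vertex is joined to one of these points, so the graph is connected.

The numbers $3j+a-2$ are distinct and lie between $2$ and $3d+1<m/2$. The numbers $jn+i$ are distinct and lie strictly between $n$ and $m$. Hence no basis element is affected by two edges of these $d$ graphs, and no basis element of $\Lambda_*$ is affected at all.

Choose a spanning tree in the $j$-th graph, and let $v_j$ be the sum of the $v_\gamma$ over its edges. Form $I_j$ by choosing one affected basis element for each edge of the tree. The vectors $\mathbf e_y-\mathbf e_{y'}$ along a spanning tree form a basis of $\mathbb Q^Y$, so both claims follow from (4.2). ∎

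### 4.4. Proof of Proposition 4.1

We use the following form of a theorem of Ostrowski [Os] and Kolchin [Ko].

**Lemma 4.4.** *Let $\mathcal X$ be a smooth irreducible variety over $\overline K$, and let $c_0$ be a point of $\mathcal X$. Let $w_1,\dots,w_s$ be rational functions that equal $1$ at $c_0$ and are multiplicatively independent modulo constants. Then the power series $\log w_i$ at $c_0$ are algebraically independent over $\overline K(\mathcal X)$.*

*Proof.* The cited theorem says that primitives which are algebraically dependent over a differential field of characteristic zero, and which introduce no new constants, have a nontrivial constant linear combination in that field. An algebraic relation would thus make a nontrivial combination $\sum a_i\,dw_i/w_i$ exact. Taking residues on a smooth compactification would give $\sum a_i\operatorname{div}(w_i)=0$, contrary to the independence of the $w_i$. ∎

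*Proof of Proposition 4.1.* We must find $c\in U$ for which (2) and (3) hold.

Choose $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_d\in\operatorname{Gal}(\overline K/\mathbb Q_p)$ inducing the $d$ embeddings of $K$. Then $\mathfrak g\otimes_{\mathbb Q_p}\overline K=(\overline K^Y)^d$, and the matrix of $\operatorname{Log}\otimes\overline K$ is
$$A(c)=\big(\log\sigma_j(u_y(\lambda)(c))\big)_{(j,y),\,\lambda}.$$

For any matrix $A$ of this shape, let $A_I$ be the square submatrix with columns in $I=I_1\cup\dots\cup I_d$. Put
$$\mu(A)=\det(A_I)\,\lambda_*-\operatorname{adj}(A_I)A\lambda_*,\qquad \Phi(c,A)=\det(A_I)\,\Delta_c(\mu(A)).$$
Here the second term of $\mu(A)$ is read as a combination of the elements of $I$. Then $A\mu(A)=0$. Moreover, $\Phi$ is a homogeneous polynomial in the entries of $A$, whose coefficients are regular functions on $H$.

Suppose that $\Phi(c,A(c))\ne0$ for some $c\in U$. Then $\operatorname{Log}$ is surjective, and $\Delta_c$ does not vanish identically on $\operatorname{Ker}(\operatorname{Log})\otimes\overline K$. Hence it does not vanish identically on $\operatorname{Ker}(\operatorname{Log})$, and we are done.

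It remains to exclude the case that $\Phi(c,A(c))=0$ on all of $U$. Let $\mathcal X=\prod_j\sigma_j(H_{\overline K})$, and embed $U$ in $\mathcal X(\overline K)$ by $c\mapsto(\sigma_jc)_j$. Fix $c_0\in U$. The entries of $A(c)$ are the logarithms of invertible functions $u_{j,y}(\lambda)$ on $\mathcal X$, pulled back from the $j$-th factor. We regard the coefficients of $\Phi$ as functions on the first factor.

Take local coordinates on $H$ at $c_0$, defined over $K$. Their $d$ conjugates arise from $\mathbb Q_p$-coordinates on $U$ by an invertible linear substitution. Consequently $\Phi(c,A(c))=0$ is an identity in the completed local ring of $\mathcal X$ at $c_0$.

The functions $u_{j,y}(\lambda)$ generate a free abelian group modulo constants. Choose a basis $w_1,\dots,w_s$ with $w_i(c_0)=1$. Each entry of $A$ is a constant plus an integral combination of the $\log w_i$.

Let $v$ be the sum of the homomorphisms $v_j$, where the valuations making up $v_j$ are taken on the $j$-th factor. By Lemma 4.4, our identity remains true when each $\log w_i$ is replaced by $\log w_i+\xi\,v(w_i)$, with $\xi$ an indeterminate. This replaces $A$ by $A+\xi M$, where
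$$M=\big(v_j(u_y(\lambda))\big)_{(j,y),\,\lambda}.$$
Since $\Phi$ is homogeneous, the top coefficient in $\xi$ gives $\Phi(c,M)=0$ for all $c$.

However, Lemma 4.3 shows that $M\lambda_*=0$ and that $M_I$ is block diagonal and invertible. Therefore
$$\Phi(c,M)=\det(M_I)^{1+|Y|}\,\Delta_c(\lambda_*),$$
which is not identically zero by Lemma 4.2. This contradiction completes the proof. ∎

## 5. Proofs of the main results

We first deduce Propositions 2.5 and 2.6 from Proposition 4.1, and then prove the theorems. For a configuration as in Proposition 4.1, we put
$$\Lambda''=\{\lambda\in\Lambda':u_o(\lambda)\in G^1\}.$$
By assertion (1) of that proposition, $\Lambda''$ has finite index in $\Lambda'$.

### 5.1. Proof of Proposition 2.5

The field $K$ has only finitely many quadratic extensions. By Lemma 2.2, it is therefore enough to show, for every $p$-adic field $K$, that one positive integer multiplies all the classes $[P,a]$ into $D(E)$.

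*Units.* Choose $P_0\in E(K)$ with $2P_0\ne O$, and apply Proposition 4.1 to the single function $X-X(P_0)$. For $b\in B(K)$ near $o$ we have $u_b(\Lambda'')\subset G^1$. The closure of this subgroup is $\exp\mathfrak l_b$, where $\mathfrak l_b$ is the $\mathbb Z_p$-span of $\log u_b(\Lambda'')$.

By assertion (2), $\mathfrak l_o$ is a lattice in $\mathfrak g$. For $b$ near $o$, the generators of $\mathfrak l_b$ are congruent to those of $\mathfrak l_o$ modulo $p\mathfrak l_o$. Hence $\mathfrak l_b=\mathfrak l_o$ by Nakayama's lemma.

As $b$ varies near $o$, the point $P_0+t_{P_0}$ covers a neighbourhood of $P_0$. Thus $[P,a]\in D(E)$ for all $P$ near $P_0$ and all $a$ near $1$. Let $V_0$ be the subgroup generated by the classes $[P,a]$ with $P\in E(K)$ and $a\in\mathcal O_K^\times$. Since $E(K)$ and $\mathcal O_K^\times$ are compact, bilinearity shows that a positive integer multiplies $V_0$ into $D(E)$.

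*A uniformizer $\pi$.* Choose a function $g$ with divisor $(Q_1)+(Q_2)+(Q_3)-3(O)$, where $Q_i\in E(K)\setminus\{O\}$ and $g(-Q_1)\ne0$. For $P\in E(K)$ close to but different from $Q_1$, the integer $e=\operatorname{val}\big(g(P)/g(-P)\big)$ is nonzero. The boundary of $\{X-X(P),g\}$ gives
$$[P,\ g(P)/g(-P)]=\sum_i[Q_i,\ X(Q_i)-X(P)].$$

If $P$ is replaced by $P+t$ with $t$ near $O$, none of the valuations in this formula changes. Subtracting the two formulas gives $e[t,\pi]\in V_0$ for all $t$ near $O$. A positive integer therefore multiplies every $[P,\pi]$ into $V_0$. This proves the proposition. ∎

### 5.2. Proof of Proposition 2.6

Let $z$ be supported on $K$-rational torsion points, and suppose that it lies in the closure of $\partial\Xi$.

Choose a configuration which, together with $K^\times$, generates a group containing the following functions:

- the entries of finitely many symbols generating a subgroup that contains $\Xi$;
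- for each $Q$ in the support of $z$, a function with divisor $n_Q(Q)-n_Q(O)$, where $n_Q$ is the order of $Q$.

After adding one or two functions $X-a$, we may assume that $r$ is odd and that $O\in|f_i|$ for some $i$. Enlarge the configuration by Proposition 4.1. Choose $\Lambda\supset\Lambda'$ with enough pairs that $u_o(\Lambda)\supset\partial\Xi$.

Every $b\in B$ satisfies $n_Qt_Q=O$ for $Q$ in the support of $z$. These points therefore do not move when $b$ is near $o$. It is thus enough to find $\nu\in\Lambda$ and $b\in B(K)$ near $o$ with $u_b(\nu)=z$, for then $z=\partial\nu_b$.

Take $\lambda_k\in\Lambda$ with $u_o(\lambda_k)\to z$. Passing to a subsequence, we may assume that $\lambda_k$ converges to some $\lambda_\infty\in\Lambda\otimes\mathbb Z_p$.

Let $\mu$ be as in Proposition 4.1(3), scaled so that it lies in $\Lambda''\otimes\mathbb Z_p$. The polynomial $\Delta(\lambda_\infty+\xi\mu)$ in $\xi$ has leading coefficient $\Delta(\mu)\ne0$. After replacing $\mu$ by an integral multiple, we may therefore assume that
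$$\Delta(\nu_\infty)\ne0,\qquad\text{where }\nu_\infty=\lambda_\infty+\mu.$$

Choose $\mu_k\in\Lambda''$ converging to $\mu$. Since $\operatorname{Log}\mu=0$, we have $u_o(\mu_k)\to1$. Hence the elements $\nu_k=\lambda_k+\mu_k\in\Lambda$ satisfy
$$\nu_k\to\nu_\infty,\qquad u_o(\nu_k)\to z.$$

Let $\mathcal B\subset B(K)$ be an open neighbourhood of $o$ on which the support of $z$ is fixed, and on which $u_b(\lambda)/u_o(\lambda)\in G^1$ for all $\lambda\in\Lambda$. It suffices to impose the latter condition on a basis of $\Lambda$. The function
$$F(\lambda,b)=\log\big(u_b(\lambda)/u_o(\lambda)\big)$$
is additive in $\lambda$ and analytic in $b$. Extending it $\mathbb Z_p$-linearly, we obtain a map of $\mathbb Q_p$-analytic manifolds
$$(\Lambda\otimes\mathbb Z_p)\times\mathcal B\to(\Lambda\otimes\mathbb Z_p)\times\mathfrak g,\qquad(\lambda,b)\mapsto(\lambda,F(\lambda,b)).$$

Its differential at $(\nu_\infty,o)$ is block triangular, with diagonal blocks the identity and $J(\nu_\infty)$. It is therefore invertible. By the inverse function theorem, the image contains a neighbourhood of $(\nu_\infty,0)$.

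For large $k$, the element $z/u_o(\nu_k)$ lies in $G^1$, and there is $b\in\mathcal B$ with
$$F(\nu_k,b)=\log\big(z/u_o(\nu_k)\big).$$
The logarithm is injective on $G^1$, so $u_b(\nu_k)=z$. This proves the proposition. ∎

### 5.3. Proofs of the theorems

*Proof of Theorem 1.1.* We first prove (1) for an elliptic curve $E$. By Lemma 2.4 and Proposition 2.5, we have $D(E)=V(E)_{\rm div}$. This subgroup has a complement killed by $N$, and the complement is finite by (2.1).

It remains to show that $D(E)\{\ell\}=0$ for every prime $\ell$. Put $L=K(\mu_\ell,E[\ell])$. By Lemma 2.1, an element of $D(E_L)[\ell]$ is represented by some $z\in Z(E_L)$ supported on $E[\ell]$. This $z$ is a limit of boundaries, hence a boundary by Proposition 2.6. Thus $D(E_L)\{\ell\}=0$.

Restriction maps the divisible group $D(E)\{\ell\}$ into $D(E_L)\{\ell\}$. So $D(E)\{\ell\}$ is killed by $[L:K]$, and hence is zero.

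Now let $C$ be as in the theorem. Over a finite extension $L$, the curve has a rational point and there is an isogeny $\operatorname{Jac}(C_L)\to\prod E_i$. Choose an isogeny in the opposite direction such that the composite is multiplication by an integer $N_0\geq1$.

Both isogenies are induced by divisorial correspondences, and these act on the groups $V$. A correspondence that induces zero on the Jacobian is linearly equivalent to a sum of fibres of the two projections. Such fibres act as zero on $V(C_L)$, since they act either through restriction to a closed point or through the norm to $L^\times$. Consequently, multiplication by $N_1=N_0[L:K]$ on $V(C)$ factors through $\bigoplus V(E_i)$.

Since $V(C)[N_1]$ is finite, it follows that $V(C)_{\rm tors}$ is finite. It also follows that the divisible group $V(C)\otimes\mathbb Q/\mathbb Z$ is killed by $N_1$, and hence is zero. Thus $V(C)/V(C)_{\rm tors}$ is uniquely divisible. A finite torsion subgroup is a direct summand, so claim (1) follows.

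By (1), the group $SK_1(C)$ has finite torsion, so $\varprojlim_nSK_1(C)[\ell^n]=0$. Passing to the limit in (2.1), we find that $H^2_{\mathcal M}(C,\mathbb Z(2))$ has dense image in the finitely generated $\mathbb Z_\ell$-module $H^2_{\rm et}(C,\mathbb Z_\ell(2))$. The $\mathbb Z_\ell$-span of this image is closed, and so is the whole module. This proves claim (2). ∎

*Proof of Theorem 1.2.* We have $K_1(E)\cong K^\times\oplus K^\times\oplus V(E)$, so we need only identify $V(E)_{\rm tors}$. We argue as in [KY, §2]. The direct limit of (2.1) presents the finite group $SK_1(E)\{\ell\}$ as the quotient of $H^2_{\rm et}(E,\mathbb Q_\ell/\mathbb Z_\ell(2))$ by a divisible subgroup. Hence
$$SK_1(E)\{\ell\}\cong H^2_{\rm et}(E,\mathbb Q_\ell/\mathbb Z_\ell(2))^{\rm red}.$$

The point $O$ splits the Hochschild–Serre spectral sequence, and $H^2(K,\mathbb Q_\ell/\mathbb Z_\ell(2))=0$ by local duality. The right-hand side is therefore
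$$\mu_{\ell^\infty}(K)\oplus H^1(K,E[\ell^\infty](1))^{\rm red}.$$
The left-hand side is $\mu_{\ell^\infty}(K)\oplus V(E)\{\ell\}$. Cancelling the common finite summand and using local duality again, we obtain
$$V(E)\{\ell\}\cong H^2(K,T_\ell E(1))_{\rm tors}\cong\big((T_\ell E)_{\operatorname{Gal}(\overline K/K)}\big)_{\rm tors}.$$
This completes the proof. ∎
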